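\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Homeo}{\operatorname{Homeo}}

\title{Characterization of boundary values of bi-Lipschitz deformations in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the boundary values of bi-Lipschitz deformations of a ball in $\R^3$, and in $\R^n$ for $n\ge5$. Unlike in the plane, a bi-Lipschitz embedding of the sphere need not extend. We prove that it extends if and only if every limit of rescalings of the enclosed domain is simply connected. The same condition governs the quasiconformal extension of quasisymmetric data. Both facts come from a mapping theorem: a domain in $\R^3$ is quasiconformally equivalent to a ball if and only if, in its quasihyperbolic metric, it is uniformly simply connected and quasi-isometric to hyperbolic space. As applications, we characterize quasispheres and identify Dirichlet data of finite energy in three-dimensional elasticity.
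\end{abstract}

\section{Introduction}

Our purpose is to determine which displacements of the boundary of a three-dimensional body can be continued to a bi-Lipschitz deformation of the whole body. The question comes from nonlinear elasticity. There one minimizes
\begin{equation}\label{energy}
J(y)=\int_\Omega W(\nabla y(x))\,dx
\end{equation}
among injective, orientation-preserving maps with $y=\varphi$ on $\partial\Omega$, and $W$ blows up as the determinant tends to zero. The existence theorems \cite{ball77,ball81,ciarlet} assume that at least one competitor has finite energy. This is a hypothesis on $\varphi$, and linear trace theory cannot verify it.

Bene\v{s}ov\'a and Kru\v{z}\'{\i}k \cite{BK} consider the class $W^{1,p,-p}_+$ of orientation-preserving homeomorphisms that lie in $W^{1,p}$ together with their inverses; for $p=\infty$ these are understood to be bi-Lipschitz. They describe its gradient Young measures for $n=2$ and $p=\infty$. They also single out the description of its traces as the ingredient on which both their method and the choice of Dirichlet data depend. In their setting that description is simple: every bi-Lipschitz embedding of the circle extends to the disc \cite{tukia,DP,kovalev}. For planar results with finite exponents see \cite{KO,KOX}.

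In space the corresponding statement is false. Wild spheres of Fox--Artin type \cite{FA} can be parametrized in a bi-Lipschitz way (see \cite{LV}), and then there may be no injective extension at all. Excluding wild surfaces does not restore uniform bounds. The finite stages of that construction are tame and uniformly bi-Lipschitz, but uniformly bi-Lipschitz extensions of them would converge to an extension of the wild limit. Positive results are available when the surface is already known to have a bi-Lipschitz or quasiconformal collar \cite{gehring,GauldV}, when it is the round sphere \cite{TV82,HKO}, and for special families such as snowballs \cite{meyer}. To our knowledge, no necessary and sufficient geometric condition was known.

We show that wildness in the limit is the only obstruction. A bi-Lipschitz embedding of the sphere has a bi-Lipschitz extension \emph{if and only if every blow-up of the enclosed domain is simply connected} (Theorem~\ref{traces}).

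The proof also addresses an older problem, which goes back to Gehring and V\"ais\"al\"a \cite{GehV}: which domains in space are quasiconformal images of a ball? Answers are known for special classes, for instance cylinders \cite{Vcyl}. Tukia and V\"ais\"al\"a \cite{TV81} proved that it suffices to have a homeomorphism from the ball which, like its inverse, is uniformly continuous in the quasihyperbolic metrics. Theorem~\ref{mapping} gives a criterion for arbitrary domains in which no homeomorphism is presupposed.

\begin{remark}[Topological background]
By a theorem of Bing \cite{bing}, a sphere in $\R^3$ is tame if small loops in its complement contract in small subsets of the complement. Our condition asks in addition that the contraction keep a definite distance from the surface. Conditions of this kind were studied by Heinonen and Yang \cite{HY} and by Alestalo \cite{alestalo}. Related rigidity results for manifolds of bounded geometry have been obtained by surgery in high dimensions; see \cite{attie}.
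\end{remark}

The main difficulty is that topology produces homeomorphisms without estimates. We first use the $\alpha$-approximation theorem \cite{CF,jakobsche} to obtain, for every location and scale, a parametrization that is controlled there. The radial squeezing in this step is a familiar device of controlled topology; cf.~\cite{FH}. These parametrizations are unrelated to each other, and they cannot be averaged. We combine them by a gluing procedure that runs through all scales and uses a bounded number of them near each point. Its elementary step is taken from Connelly's proof of the collaring theorem \cite{connelly}. The use of compact families of embeddings, and the final smoothing, are due to Tukia and V\"ais\"al\"a \cite{TV81,TV82}.

\begin{remark}[Scope]
Dimension four is excluded because the smoothing theorem is not available there; cf.~\cite{DS}. Our constants are uniform but not explicit. We treat bodies that are bi-Lipschitz images of a ball. For $p<\infty$ we describe traces only among quasisymmetric data that satisfy our condition.
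\end{remark}

Section~\ref{prelim} collects the tools and Section~\ref{results} states the results. In Section~\ref{proofs} they are reduced to one theorem, which is proved by the gluing technique in Section~\ref{gluing}.

\section{Preliminaries}\label{prelim}

Throughout, $n\ge3$ and $n\ne4$. We write $B$ for the open unit ball, $S=\partial B$, and $\HH=\R^{n-1}\times(0,\infty)$. A fixed M\"obius map identifies $B$ with $\HH$ and $0$ with $o=(0,1)$. The hyperbolic distance in either model is denoted by $h$. Composition is often written as juxtaposition.

For a domain $D\subsetneq\R^n$ let $\delta_D(x)=\dist(x,\partial D)$. The \emph{quasihyperbolic distance} $k_D(x,x')$ is the infimum of $\int_\gamma ds/\delta_D$ over paths in $D$ from $x$ to $x'$. It is geodesic and invariant under similarities, and $k_\HH=h$. Its closed balls $B_D(x,r)$ are compact, and
\begin{equation}\label{qh}
|x'-x|\le e^r\delta_D(x),\qquad e^{-r}\le\delta_D(x')/\delta_D(x)\le e^r\qquad\text{for }x'\in B_D(x,r).
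\end{equation}

\begin{definition}
Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $\varphi$ is $\eta$-quasisymmetric if $|a-b|\le s|a-c|$ implies $|\varphi(a)-\varphi(b)|\le\eta(s)|\varphi(a)-\varphi(c)|$.

A map $f:D\to B$ is an $A$-quasi-isometry if every point of $B$ is within $h$-distance $A$ of $f(D)$ and
\[
A^{-1}k_D(x,x')-A\le h(f(x),f(x'))\le A\,k_D(x,x')+A\qquad\text{for all }x,x'\in D.
\]
\end{definition}

Bi-Lipschitz embeddings are quasisymmetric. Every quasi-isometry is at bounded distance from a Lipschitz one, with constants depending only on $n$ and $A$. To see this, average its values at the centres of Whitney cubes with a Whitney partition of unity, in the hyperboloid model.

We use the following four results.

\begin{theorem}[Distortion, from \cite{GO}]\label{GO}
A $K$-quasiconformal homeomorphism $y:D\to D'$ between proper subdomains of $\R^n$ satisfies $k_{D'}(y(x),y(x'))\le C\max\{k_D(x,x'),k_D(x,x')^\gamma\}$, where $C,\gamma>0$ depend only on $n$ and $K$.
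\end{theorem}

\begin{theorem}[Smoothing, from {\cite[Section 7]{TV81}}]\label{TV}
Let $n\neq4$ and let $G:D\to D'$ be a homeomorphism between proper subdomains of $\R^n$. Suppose that $G$ and $G^{-1}$ have a modulus of continuity $\omega$ in the quasihyperbolic metrics. Then there is a homeomorphism $y:D\to D'$ which is $L(n,\omega)$-bi-Lipschitz in these metrics and satisfies $k_{D'}(y(x),G(x))\le1$ for all $x$.
\end{theorem}

Let $u:D\to B$ have a homotopy inverse $g$, with homotopies $H:ug\simeq\id_B$ and $H':gu\simeq\id_D$. The \emph{tracks} of $u$ are the subsets $H(\{z\}\times[0,1])$ and $u(H'(\{x\}\times[0,1]))$ of $B$. Given an open cover $\beta$ of $B$, we call $u$ a \emph{$\beta$-equivalence} if $g,H,H'$ can be chosen so that every track lies in a member of $\beta$.

\begin{theorem}[$\alpha$-approximation, from \cite{CF} for $n\ge5$ and \cite{jakobsche} for $n=3$]\label{alpha}
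For every open cover $\alpha$ of $B$ there is an open cover $\beta$ with the following property. If $D\subset\R^n$ is a domain and $u:D\to B$ is a proper $\beta$-equivalence, then there is a homeomorphism $v:D\to B$ such that, for each $x$, the points $u(x)$ and $v(x)$ lie in a common member of $\alpha$.
\end{theorem}

The original statements concern general manifolds. For $n=3$ they require the absence of fake cells, which holds for domains in $\R^3$.

\begin{theorem}[Lifting of compact sets, from \cite{michael}]\label{michael}
If $\mathcal E$ is completely metrizable, $\mathcal P$ is a compact metric space and $\mathcal E\to\mathcal P$ is a continuous open surjection, then some compact subset of $\mathcal E$ is mapped onto $\mathcal P$.
\end{theorem}

\subsection{Limits of domains}

A domain is \emph{normalized} if $0\in D$ and $\delta_D(0)=1$. For normalized domains, $D_j\to D$ means that each compact $K\subset D$ lies in $D_j$ for large $j$ and that $\delta_{D_j}\to\delta_D$ uniformly on $K$.

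Every sequence has a convergent subsequence. Indeed, the functions $\dist(\cdot,\R^n\setminus D_j)$ subconverge locally uniformly, and we take for $D$ the component containing $0$ of the set where the limit is positive. Comparing lengths on compact balls of $D$ shows that $k_{D_j}\to k_D$ locally uniformly. It also shows that, for $x\in D$, $r>0$ and large $j$,
\begin{equation}\label{balls}
B_D(x,r)\subset B_{D_j}(x,r+1),\qquad B_{D_j}(x,r)\subset B_D(x,r+1).
\end{equation}

A \emph{blow-up} of a class $\mathcal D$ of domains is a limit of domains $(D_j-x_j)/\delta_{D_j}(x_j)$ with $D_j\in\mathcal D$ and $x_j\in D_j$. Blow-ups of a single domain $D$ are those of $\{D\}$. They include the normalized copies of $D$ itself.

\section{Main results}\label{results}

\begin{definition}\label{usc}
A domain $D\subsetneq\R^n$ is uniformly simply connected, with function $\Lambda$, if for all $x\in D$ and $r>0$ every loop in $B_D(x,r)$ is null-homotopic in $B_D(x,\Lambda(r))$. It is uniformly contractible, with function $\Lambda$, if every inclusion $B_D(x,r)\subset B_D(x,\Lambda(r))$ is null-homotopic.
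\end{definition}

\begin{remark}
In Euclidean terms, the first condition says that for every $\varepsilon>0$ there is $C$ with the following property. A loop in $D$ of diameter at most $d$, at distance at least $\varepsilon d$ from $\partial D$, bounds a singular disc in $D$ of diameter at most $Cd$, at distance at least $d/C$ from $\partial D$.
\end{remark}

The \emph{inner domain} of an embedding $\varphi:S\to\R^n$ is the bounded component of $\R^n\setminus\varphi(S)$. For $z\in B$ write $z=(1-t)\xi$ with $\xi\in S$ and $0<t\le1$, fixing any $\xi$ if $z=0$. Put
\[
\rho(z)=\diam\varphi(\{\xi'\in S:\ |\xi'-\xi|\le t\}).
\]
Our first theorem characterizes traces.

\begin{theorem}\label{traces}
Let $n\ge3$, $n\ne4$, and let $\varphi:S\to\R^n$ be an $\eta$-quasisymmetric embedding with inner domain $D$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\varphi$ extends to a homeomorphism $y:\overline B\to\overline D$ that is quasiconformal in $B$;
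\item[(ii)] $D$ is uniformly simply connected;
\item[(iii)] every blow-up of $D$ is simply connected.
\end{enumerate}
If $\varphi$ is $L$-bi-Lipschitz, they are also equivalent to
\begin{enumerate}
\item[(iv)] $\varphi$ extends to a bi-Lipschitz homeomorphism $y:\overline B\to\overline D$.
\end{enumerate}
Under {\rm(ii)}, with function $\Lambda$, the extension can be chosen locally bi-Lipschitz in $B$ with
\begin{equation}\label{gradient}
|\nabla y(z)|\le C\rho(z)/t,\qquad |(\nabla y(z))^{-1}|\le Ct/\rho(z)\qquad\text{a.e.},
\end{equation}
where $C=C(n,\eta,\Lambda)$. Its bi-Lipschitz constant in {\rm(iv)} depends only on $n$, $L$ and $\Lambda$.
\end{theorem}

The second theorem makes no assumption on the boundary.

\begin{theorem}\label{mapping}
Let $n\ge3$, $n\ne4$. A domain $D\subsetneq\R^n$ is quasiconformally equivalent to $B$ if and only if it is uniformly contractible and admits a quasi-isometry $D\to B$. For $n=3$, ``uniformly contractible'' may be replaced by ``uniformly simply connected''.
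\end{theorem}

Applying Theorem~\ref{traces} on both sides of a surface gives the following.

\begin{corollary}\label{quasispheres}
Let $\Sigma\subset\R^n$ be a topological $(n-1)$-sphere with inner domain $D$. Let $\iota$ be an inversion centred at a point of $D$, and let $D^*$ be the inner domain of $\iota(\Sigma)$. Then $\Sigma$ is the image of $S$ under a quasiconformal homeomorphism of $\R^n\cup\{\infty\}$ if and only if $\Sigma$ is a quasisymmetric image of $S$ and both $D$ and $D^*$ are uniformly simply connected.

If $n=3$ and $\Sigma$ is Ahlfors $2$-regular, being a quasisymmetric image of $S$ may be replaced by being linearly locally contractible.
\end{corollary}

The extension is also optimal for finite exponents.

\begin{proposition}\label{finite}
Let $n<p<\infty$ and let $\varphi$ be quasisymmetric and satisfy {\rm(ii)}. Then $\varphi$ extends to a homeomorphism $\overline B\to\overline D$ that is of class $W^{1,p}$ together with its inverse if and only if
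\begin{equation}\label{besov}
\int_B\Big[\Big(\frac{\rho(z)}{1-|z|}\Big)^p+\Big(\frac{\rho(z)}{1-|z|}\Big)^{n-p}\Big]dz<\infty .
\end{equation}
\end{proposition}

\begin{remark}\mbox{}
\begin{enumerate}
\item Let $\overline\Omega\subset\R^3$ be a bi-Lipschitz image of $\overline B$, for instance a cube. By Theorem~\ref{traces}, the traces of $W^{1,\infty,-\infty}_+(\Omega;\R^3)$ are exactly the positively oriented bi-Lipschitz embeddings of $\partial\Omega$ that satisfy {\rm(ii)}. For such data the energy \eqref{energy} has a finite competitor whenever $W$ is finite and continuous on matrices with positive determinant. Hence the existence theorems of \cite{ball77,ball81} apply.
\item Neither condition in Theorem~\ref{mapping} can be dropped. A slab in $\R^3$ is uniformly contractible but is not a quasiconformal ball \cite{GehV}. The inner domain of a bi-Lipschitz sphere that is wild from the inside is quasi-isometric to $B$ by Lemma~\ref{qi}, but it violates {\rm(ii)}.
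\item A visual Gromov hyperbolic space is quasi-isometric to hyperbolic $n$-space exactly when its boundary at infinity is quasisymmetric to $S$ \cite{BS}. Thus Theorem~\ref{mapping} reduces the metric part of the mapping problem in $\R^3$ to the two-dimensional uniformization problem treated in \cite{BonkK}.
\end{enumerate}
\end{remark}

\section{Proofs}\label{proofs}

In this section we take for granted Theorem~\ref{glue}, whose proof occupies Section~\ref{gluing}.

\subsection{Proof of Theorems \ref{traces} and \ref{mapping} -- necessity}

Let $y:B\to D$ be quasiconformal. By Theorem~\ref{GO}, applied to $y$ and $y^{-1}$, the map $y^{-1}$ is a quasi-isometry. The preimage of $B_D(x,r)$ therefore lies in a hyperbolic ball of controlled radius. That ball is contractible, and its image lies in $B_D(x,\Lambda(r))$ for a suitable $\Lambda$. So $D$ is uniformly contractible.

This proves necessity in Theorem~\ref{mapping} and the implications (iv)$\Rightarrow$(i)$\Rightarrow$(ii). The equivalence of (ii) and (iii) is part of the next lemma.

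\begin{lemma}\label{blowups}
The members of a class $\mathcal D$ are uniformly contractible with a common function $\Lambda$ if and only if all blow-ups of $\mathcal D$ are contractible. In that case the blow-ups are uniformly contractible with function $\Lambda(r+1)+1$. The same holds for simple connectivity.
\end{lemma}

\begin{proof}
Suppose that $\Lambda$ exists and that $D_j\to U$ are normalized copies of members of $\mathcal D$. By \eqref{balls}, $B_U(x,r)$ contracts in $B_{D_j}(x,\Lambda(r+1))\subset B_U(x,\Lambda(r+1)+1)$ for large $j$. Hence all homotopy groups of $U$ vanish, and $U$ is contractible.

If no $\Lambda$ exists, there are $r$ and normalized copies $D_j\to U$ such that $B_{D_j}(0,r)$ does not contract in $B_{D_j}(0,j)$. For large $j$ these balls of radius $r$ lie in one compact connected polyhedron $K\subset U$. If $U$ were contractible, $K$ would contract in a compact subset of $U$. By \eqref{balls}, that set lies in $B_{D_j}(0,j)$ for large $j$, a contradiction.

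For loops the argument is the same, because $\pi_1(K)$ is finitely generated.
\end{proof}

\subsection{Proof of Theorem \ref{mapping} -- sufficiency}

If $D$ is uniformly contractible, Theorem~\ref{glue} gives a homeomorphism $B\to D$ that is bi-Lipschitz from $h$ to $k_D$. Both metrics are conformal to the Euclidean one, so this map is quasiconformal.

Now let $n=3$ and let $D$ be only uniformly simply connected. A blow-up $U$ of $D$ is simply connected by Lemma~\ref{blowups}. It also admits a quasi-isometry to $B$: normalize a Lipschitz quasi-isometry of $D$ by similarities and hyperbolic isometries, and apply the Arzel\`a--Ascoli theorem. Hence $U$ has one end, so $H^1_c(U)$ injects into $H^1(U)=0$. Poincar\'e duality gives $H_2(U)=0$, and $H_3(U)=0$ because $U$ is open. By the theorems of Hurewicz and Whitehead, $U$ is contractible. Lemma~\ref{blowups} now shows that $D$ is uniformly contractible. \qed

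\subsection{Proof of Theorem \ref{traces} -- sufficiency}

Let $z=(1-t)\xi$ and $z'=(1-t')\xi'$. The distance $h(z,z')$ is bounded exactly when the two caps defining $\rho(z)$ and $\rho(z')$ have diameters comparable to that of their union. Quasisymmetric maps preserve this property in both directions \cite[Proposition 10.8]{heinonen}. Thus, with bounds depending only on each other and on $\eta$,
\begin{equation}\label{qs}
h(z,z')\ \text{is bounded}\iff \frac{\rho(z)}{\rho(z')}+\frac{\rho(z')}{\rho(z)}+\frac{|\varphi(\xi)-\varphi(\xi')|}{\rho(z)}\ \text{is bounded}.
\end{equation}
The next two lemmas are known in substance; cf.~\cite{Vinv,BS}.

\begin{lemma}\label{limit}
Let $\varphi_j$ be $\eta$-quasisymmetric embeddings with inner domains $D_j$, and let $z_j=(1-t_j)\xi_j\in B$. Put $T_j(x)=(x-\varphi_j(\xi_j))/\rho_j(z_j)$ and $U_j=T_jD_j$. After passing to a subsequence, there is a domain $U\subsetneq\R^n$ with the homology of a point such that:
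\begin{enumerate}
\item[(a)] each compact subset of $U$ lies in $U_j$ for large $j$, and $\delta_{U_j}\to\delta_U$ uniformly on it;
\item[(b)] if $x_j\in U_j$, $x_j\to x\in\R^n$ and $\inf_j\delta_{U_j}(x_j)>0$, then $x\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m_j$ be a M\"obius self-map of $B$ with $m_j(0)=z_j$. The maps $\psi_j=T_j\varphi_jm_j$ are uniformly quasim\"obius. Take three points of the cap defining $\rho_j(z_j)$ with mutual distances comparable to $t_j$. Their preimages under $m_j$ are uniformly separated. Their images under $T_j\varphi_j$ are bounded and uniformly separated. By the compactness of normalized quasim\"obius maps \cite{Vqm}, a subsequence of $\psi_j$ converges uniformly, in the spherical metric, to an embedding $\psi:S\to\R^n\cup\{\infty\}$.

By Alexander duality the complement of $\psi(S)$ has two components $U,U'$, each with the homology of a point. Choose $a\in U$ and $a'\in U'$. The map $\psi$ has degree $\pm1$ as a map into the complement of $\{a,a'\}$. So does $\psi_j$ for large $j$, and hence $\psi_j(S)$ separates $a$ from $a'$. Passing to a subsequence and renaming, we have $a\in U_j$ and $a'\notin U_j$.

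By connectedness, compact subsets of $U$ eventually lie in $U_j$, and compact subsets of $U'$ eventually miss it. In particular $\infty\notin U$. Both assertions now follow from $\psi_j\to\psi$.
\end{proof}

We say that $x\in D$ is \emph{$M$-matched} with $z=(1-t)\xi$ if
\[
|x-\varphi(\xi)|\le M\rho(z)\qquad\text{and}\qquad\delta_D(x)\ge\rho(z)/M .
\]
Then also $\delta_D(x)\le M\rho(z)$.

\begin{lemma}\label{qi}
There is an $A$-quasi-isometry $f:D\to B$, with $A=A(n,\eta)$, such that each $x$ is $A$-matched with $f(x)$. Every blow-up of the class of inner domains of $\eta$-quasisymmetric embeddings has the homology of a point.
\end{lemma}

\begin{proof}
Given $x$, let $\varphi(\xi)$ be a nearest boundary point. We have $\rho(\xi/2)\ge c\diam\varphi(S)\ge c\,\delta_D(x)$ with $c=c(\eta)>0$. By continuity there is $t\le1/2$ with $\rho((1-t)\xi)=c\,\delta_D(x)$. Put $f(x)=(1-t)\xi$. We check three facts.

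First, $k_D(x,x')\le1$ implies $h(f(x),f(x'))\le C$, by \eqref{qh} and \eqref{qs}.

Second, there is $M=M(n,\eta)$ such that every $z$ is $M$-matched with some $x$. Otherwise we apply Lemma~\ref{limit} to counterexamples with $M=j$, and any point of $U$ gives a contradiction. By \eqref{qs}, $h(f(x),z)\le C$ for such $x$.

Third, $h(f(x),f(x'))\le R$ implies $k_D(x,x')\le C(n,\eta,R)$. Otherwise we apply Lemma~\ref{limit} to counterexamples, with $z_j=f_j(x_j)$. By \eqref{qs} and (b), $T_jx_j$ and $T_jx_j'$ subconverge to points of $U$. A path in $U$ joining these points bounds $k_{D_j}(x_j,x_j')$, by (a).

Since both metrics are geodesic, these facts show that $f$ is a quasi-isometry. Finally, Lemma~\ref{limit} with $z_j=f_j(x_j)$ shows that every blow-up is similar to one of the domains $U$.
\end{proof}

Assume (ii), and let $\mathcal D$ be the class of all inner domains with the given $\eta$ and $\Lambda$. By Lemmas~\ref{blowups} and~\ref{qi}, its blow-ups are simply connected and acyclic, hence contractible. So $D$ is uniformly contractible, with a function depending only on $n,\eta,\Lambda$.

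Theorem~\ref{glue}, applied to the map $f$ of Lemma~\ref{qi}, gives a homeomorphism $y:B\to D$ that is bi-Lipschitz from $h$ to $k_D$ and satisfies $h(f(y(z)),z)\le C$. By \eqref{qs}, $y(z)$ is $C$-matched with $z$. In particular $|y(z)-\varphi(\xi)|\le C\rho(z)$, so $y$ extends by $\varphi$ to a homeomorphism $\overline B\to\overline D$. Moreover $\delta_D(y(z))$ is comparable to $\rho(z)$. This gives \eqref{gradient} and (i).

If $\varphi$ is $L$-bi-Lipschitz, then $\rho(z)$ is comparable to $t$, so $\nabla y$ and $\nabla y^{-1}$ are bounded. As $B$ is convex, $y$ is Lipschitz. Now take $x,x'\in\overline D$. If the segment $[x,x']$ lies in $D$, we integrate $\nabla y^{-1}$ along it. If not, let $b,b'$ be its first and last points on $\partial D$. We integrate along $[x,b]$ and $[b',x']$ and use $|\varphi^{-1}(b)-\varphi^{-1}(b')|\le L|b-b'|$. Thus $y^{-1}$ is Lipschitz, which proves (iv). \qed

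\subsection{Proofs of Corollary \ref{quasispheres} and Proposition \ref{finite}}

\emph{Proof of Corollary \ref{quasispheres}.} A quasiconformal homeomorphism of $\R^n\cup\{\infty\}$ is quasim\"obius, so it is quasisymmetric between the bounded sets $S$ and $\Sigma$ \cite{Vqm}. It also shows that $D$ and $D^*$ are quasiconformal balls. This proves necessity.

Conversely, let $\varphi:S\to\Sigma$ be quasisymmetric. Extend $\varphi$ and $\iota\varphi$ to maps $y$ and $y^*$ by Theorem~\ref{traces}. Use $y$ on $\overline B$ and $\iota y^*\iota_0$ outside, where $\iota_0$ is the inversion in $S$. The resulting homeomorphism is quasiconformal off $S$, and $S$ is removable \cite[Theorem 35.1]{Vbook}.

The last assertion follows from \cite[Theorem 1.1]{BonkK}: an Ahlfors $2$-regular metric $2$-sphere is quasisymmetric to $S$ if and only if it is linearly locally contractible. \qed

\medskip
\noindent\emph{Proof of Proposition \ref{finite}.} Let $y$ be the extension from Theorem~\ref{traces}. By \eqref{gradient} and a change of variables, \eqref{besov} implies that $y$ and $y^{-1}$ are in $W^{1,p}$.

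Conversely, let $u$ be any extension as in the statement, and put $g=u^{-1}$. Fix $s\in(n,p)$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator, applied to functions extended by zero. Morrey's inequality gives $\rho(z)/t\le C\,\mathcal M(|\nabla u|^s)(z)^{1/s}$. This bounds the first term in \eqref{besov}.

For the second term, fix $z=(1-t)\xi$ and $\xi'\in S$ with $|\xi'-\xi|\le t$. Put $x_{-1}=y(z)$ and $x_i=y((1-2^{-i}t)\xi')$ for $i\ge0$. Then $x_i\to\varphi(\xi')$ and $k_D(x_i,x_{i+1})\le C$. Quasisymmetric maps on connected spaces admit a control function of power type \cite[Chapter 11]{heinonen}, so $\delta_D(x_i)\le C2^{-\gamma i}\rho(z)$ for some $\gamma>0$.

Consecutive points are joined by a bounded number of Whitney balls, all within distance $C\rho(z)$ of $y(z)$. Applying Morrey's inequality on these balls and summing, we get
\[
|g(y(z))-\xi'|\le C\rho(z)\,\mathcal M(|\nabla g|^s)(y(z))^{1/s}.
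\]
Two choices of $\xi'$ at distance $t$ from each other give $t/\rho(z)\le C\,\mathcal M(|\nabla g|^s)(y(z))^{1/s}$. We integrate the $p$-th power over $D$ and change variables by $y$. \qed

\section{Gluing technique preserving uniform continuity}\label{gluing}

It remains to prove the theorem on which all the above results rest.

\begin{theorem}\label{glue}
Let $n\ge3$, $n\ne4$. Let $D\subsetneq\R^n$ be uniformly contractible with function $\Lambda$, and let $f:D\to\HH$ be an $A$-quasi-isometry. Then there is a homeomorphism $y:\HH\to D$ that is $C$-bi-Lipschitz from $h$ to $k_D$ and satisfies $h(f(y(z)),z)\le C$ for all $z$. The constant $C$ depends only on $n$, $A$ and $\Lambda$.
\end{theorem}

\noindent\textbf{\emph{Part 1 of the proof: Outline and notation}}

After enlarging $A$ we may assume that $f$ is $A$-Lipschitz. By Theorem~\ref{TV}, it suffices to find a homeomorphism $G:\HH\to D$ such that
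\begin{equation}\label{goal}
h(fG(z),z)\le C\quad\text{for all }z,\qquad G\text{ and }G^{-1}\text{ are uniformly continuous for $h$ and $k_D$,}
\end{equation}
with a modulus depending only on $n,A,\Lambda$. Part 2 produces homeomorphisms with the right behaviour at infinity. Part 3 selects a compact family of them. Part 4 builds from this family a collar at every scale, and Part 5 stacks the collars.

Constants will depend only on $n,A,\Lambda$. In compactness statements the pair $(D,f)$ is allowed to vary. In Parts 1 and 2 we use the ball model.

Call $(D,f)$ a \emph{normalized pair} if it satisfies the above hypotheses, $D$ is normalized, and $h(f(0),0)\le A$. We write $(D_j,f_j)\to(D,f)$ if $D_j\to D$ and $f_j\to f$ locally uniformly on $D$. Let $\mathcal P$ be the set of all limits of normalized pairs. Its members satisfy the same hypotheses, with $\Lambda(r+1)+1$ in place of $\Lambda$.

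The space $\mathcal P$ is compact and metrizable. Indeed, every sequence subconverges by the Arzel\`a--Ascoli theorem. Convergence is equivalent to uniform convergence of the maps $e^{-k_D(0,\cdot)}(1,f)$, extended by zero to $\R^n$.

A \emph{chart} for $(D,f)$ is a homeomorphism $F:B\to D$ such that $\Phi=fF$ extends continuously to $\overline B$ by the identity on $S$. Note that
\begin{equation}\label{Phi}
\Phi(B)\subset B,\qquad \Phi^{-1}(\xi)=\{\xi\}\quad\text{for }\xi\in S.
\end{equation}
Charts $F_j$ for pairs $(D_j,f_j)\to(D,f)$ \emph{converge} to a chart $F$ if $F_j\to F$ locally uniformly in $B$ and $f_jF_j\to fF$ uniformly on $\overline B$.

\medskip
\noindent\textbf{\emph{Part 2 of the proof: Existence and stability of charts}}

\begin{lemma}\label{lift}
Let $(D,f)\in\mathcal P$. Let $Z$ be a locally compact polyhedron of dimension at most $n+1$, and $Z_0$ a closed subpolyhedron. Let $\phi:Z\to B$ and $w:Z_0\to D$ be continuous, with $h(fw,\phi)\le C_0$ on $Z_0$. Then $w$ extends continuously to $Z$ with $h(fw,\phi)\le C_1$, where $C_1=C_1(C_0,n,A,\Lambda)$.
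\end{lemma}

\begin{proof}
Triangulate $(Z,Z_0)$ so that the image under $\phi$ of each simplex has $h$-diameter at most $1$. Send each vertex $v\notin Z_0$ to a point $x$ with $h(f(x),\phi(v))\le A$. Then extend over the simplices in order of dimension. At each stage the boundary of a simplex is mapped into a quasihyperbolic ball of bounded radius, and we contract it in a larger ball of bounded radius.
\end{proof}

\begin{lemma}\label{squeeze}
Let $\Phi:\overline B\to\overline B$ be continuous, equal to the identity on $S$, with $\Phi(B)\subset B$. Fix $C_0$ and put $W_z=\{w\in B:\ h(\Phi(w),z)\le C_0\}$. Let $u:D\to B$ be a proper map and a homotopy equivalence, each track of which lies in some $W_z$. Then there is a homeomorphism $v:D\to B$ such that $|v(x)-u(x)|\to0$ as $x$ leaves the compact subsets of $D$.

Moreover, for $0<\varepsilon<1$ there is $R=R(\varepsilon,\Phi,C_0)$ with the following property. If each track that is not a point lies in some $W_z$ with $h(0,z)\ge R$, then we can also achieve $|v-u|\le2\varepsilon$.
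\end{lemma}

\begin{proof}
By \eqref{Phi}, the sets $W_z$ that meet a given compact subset of $B$ have relatively compact union in $B$. As $|z|\to1$, the sets $W_z$ approach $S$ and their diameters tend to $0$. Let $\alpha$ consist of the Euclidean balls with centres $w\in B$ and radii $\varepsilon(1-|w|)/4$. Take $\beta$ from Theorem~\ref{alpha}.

Put $b_0=0$ for the first assertion and $b_0=1-\varepsilon$ for the second. Using Lebesgue numbers of $\beta$ on compact sets, choose $b_0<b_1<\dots\to1$ and $\varepsilon_i>0$ with this property: for $i\ge1$, every subset of $\{b_{i-1}<|w|<b_{i+2}\}$ whose radial projection to $S$ has diameter at most $\varepsilon_i$ lies in a member of $\beta$. If $b_0=0$, we also require that $\{|w|\le b_1\}$ lie in a member of $\beta$.

Put $a_0=b_0$. Choose $a_1<a_2<\dots\to1$ inductively so that each $W_z$ meeting $\{|w|\ge a_i\}$ lies in $\{|w|>a_{i-1}\}$ and has radial projection of diameter at most $\varepsilon_i$. Let $c$ be a radial homeomorphism of $B$ that is the identity on $\{|w|\le b_0\}$ and takes the sphere of radius $a_i$ to the sphere of radius $b_i$.

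Suppose that $W_z$ meets $\{a_i\le|w|\le a_{i+1}\}$ with $i\ge1$. Then it lies in $\{a_{i-1}<|w|<a_{i+2}\}$, so $c(W_z)$ lies in a member of $\beta$. The remaining sets $W_z$ lie in $\{|w|<a_1\}$. If $b_0=0$, their images also lie in a member of $\beta$. If $b_0=1-\varepsilon$, they are excluded by taking $R$ large.

Thus $cu$ is a proper $\beta$-equivalence. Theorem~\ref{alpha} gives a homeomorphism $v$ with $|v-cu|\le\varepsilon(1-|cu|)$. It remains to note that $|c(w)-w|\to0$ as $|w|\to1$, and that $|c(w)-w|\le\varepsilon$ if $b_0=1-\varepsilon$.
\end{proof}

\begin{lemma}\label{charts}
{\rm(a)} Every $(D,f)\in\mathcal P$ has a chart.

{\rm(b)} If $(D_j,f_j)\to(D,f)$ in $\mathcal P$ and $F$ is a chart for $(D,f)$, then there are charts $F_j$ for $(D_j,f_j)$ that converge to $F$.
\end{lemma}

\begin{proof}
(a) Lemma~\ref{lift} with $\phi=\id_B$ gives $g:B\to D$ with $h(fg,\id)\le C$. We join $fg$ to $\id_B$ along geodesics. The same lemma on $D\times[0,1]$, with $\phi(x,s)=f(x)$, joins $gf$ to $\id_D$. All tracks of $f$ then lie in hyperbolic balls of a fixed radius. Apply Lemma~\ref{squeeze} with $\Phi=\id$ and $u=f$. The map $F=v^{-1}$ is a chart.

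(b) Fix $R\ge1$ and a compact polyhedron $K\subset D$ containing $B_D(0,R+1)$. For large $j$ we have $B_{D_j}(0,R)\subset K\subset D_j$, and $h(f_j,f)\le1/R$ on $K$. Lemma~\ref{lift} extends the identity of $K$ to maps $u_j:D_j\to D$ and $g_j:D\to D_j$ with
\[
h(fu_j,f_j)\le C,\qquad h(f_jg_j,f)\le C .
\]
We apply the lemma again on $D\times[0,1]$ and on $D_j\times[0,1]$. This gives homotopies $H:u_jg_j\simeq\id_D$ and $H':g_ju_j\simeq\id_{D_j}$, stationary on $K$, with
\[
h(fH(x,s),f(x))\le C,\qquad h(fu_jH'(x,s),f_j(x))\le C .
\]
Here $C$ is independent of $R$ and $j$.

Let $\Phi=fF$, and define $W_z$ with $C_0=C$. The proper map $F^{-1}u_j:D_j\to B$ has the homotopy inverse $g_jF$, and each of its tracks lies in some $W_z$. For a track that is not a point we may take $z=f(x)$ or $z=f_j(x)$ with $x\notin K$. Then $h(0,z)\ge R/A-2A$.

Now let $R=R_j\to\infty$ slowly, using (a) for the finitely many initial indices. Lemma~\ref{squeeze} gives homeomorphisms $F_j:B\to D_j$ such that the maps $\theta_j=F^{-1}u_jF_j$ tend to the identity uniformly. It also gives $|\theta_j(w)-w|\to0$ as $|w|\to1$, for each $j$. Since $fu_jF_j=\Phi\theta_j$ and $h(fu_j,f_j)\le C$, each $F_j$ is a chart.

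Next, $|fu_j-f_j|\to0$ uniformly on $D_j$. On $K$ this holds by construction. Off $K$ it holds because the two points are at bounded hyperbolic distance from each other and far from $0$. Hence $f_jF_j\to\Phi$ uniformly.

It follows that $F_j$ maps a given compact subset of $B$ into a ball $B_{D_j}(0,R')$ with $R'$ independent of $j$. There $u_j=\id$ for large $j$. So $F_j=F\theta_j\to F$ on that compact set.
\end{proof}

\noindent\textbf{\emph{Part 3 of the proof: A compact family of charts}}

Let $\mathcal E$ be the set of triples $(D,f,F)$ with $(D,f)\in\mathcal P$ and $F$ a chart. Via $\Phi=fF$ we regard it as a subset of the completely metrizable space
\[
\mathcal P\times C(B;\R^n)\times C(\overline B;\overline B).
\]
It is a $G_\delta$ subset. Indeed, the requirements that $F$ be injective and that $F(B)\subset D$ are countable intersections of open conditions, as one sees by exhausting $B$ by compact sets. On the set they define, the conditions $\Phi=fF$ in $B$ and $\Phi=\id$ on $S$ are closed. Together these conditions make $F:B\to D$ injective and proper, hence a homeomorphism onto $D$.

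By Lemma~\ref{charts}, the projection $\mathcal E\to\mathcal P$ is onto and open. Theorem~\ref{michael} therefore gives a \emph{compact} set $\mathcal K\subset\mathcal E$ that contains a chart for every pair in $\mathcal P$.

\begin{lemma}\label{transition}
Let $F_j\to F$ and $F_j'\to F'$ be two convergent sequences of charts for the same pairs. Then the maps $F_j^{-1}F_j'$, extended by the identity on $S$, are homeomorphisms of $\overline B$ and converge uniformly to $F^{-1}F'$.
\end{lemma}

\begin{proof}
Let $w_j\to w$ in $\overline B$, and suppose that $F_j^{-1}F_j'(w_j)\to w'$. With $\Phi=fF$ and $\Phi'=fF'$, we get $\Phi(w')=\Phi'(w)$. If $w\in S$, then \eqref{Phi} forces $w'=w$. If $w\in B$, then $w'\in B$ and $F(w')=F'(w)$. In both cases $w'=F^{-1}F'(w)$. Constant sequences give continuity, and general sequences give uniform convergence.
\end{proof}

From now on we use the half-space model, and $(D,f)$ is the pair in Theorem~\ref{glue}. For $z=(\xi,t)\in\HH$, choose $x_z\in D$ with $h(f(x_z),z)\le A$. Put
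\[
m_z(w)=(\xi,0)+tw,\qquad \sigma_z(x)=x_z+\delta_D(x_z)x .
\]
The pair $(D_z,f_z)=(\sigma_z^{-1}D,\ m_z^{-1}f\sigma_z)$ is normalized. Choose a chart $F_z$ for it from $\mathcal K$, and put $\Phi_z=f_zF_z$.

Let $X$ be the disjoint union of $D$ and the closed lower half-space $\{t\le0\}$. Define a bijection $E_z:\R^n\to X$ by
\[
E_z=\sigma_zF_z\ \text{ on }\HH,\qquad E_z=m_z\ \text{ on }\{t\le0\}.
\]
By Lemma~\ref{transition}, the maps $E_z^{-1}E_{z'}$ are homeomorphisms of $\R^n$. So $X$ carries a topology in which every $E_z$ is a homeomorphism, and it induces the usual one on $D$. Extend $f$ and $\Phi_z$ by the identity on $\{t\le0\}$. Then $fE_z=m_z\Phi_z$, and $f:X\to\R^n$ is continuous.

We give $\Homeo(\R^n)$ the topology of locally uniform convergence, which makes it a topological group. The following two properties will be used.
\begin{enumerate}
\item[(P1)] The maps $\Phi_z$ are equicontinuous and uniformly bounded on compact sets. If $\Phi_{z_j}(w_j)\to0$, then $w_j\to0$. For compact $K\subset\HH$, the sets $\Phi_z^{-1}(K)$ lie in a fixed compact subset of $\HH$.
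\item[(P2)] For each $R$, the maps $E_z^{-1}E_{z'}$ with $h(z,z')\le R$ form a precompact subset of $\Homeo(\R^n)$.
\end{enumerate}
Property (P1) follows from \eqref{Phi} and the compactness of $\mathcal K$.

For (P2), put $\mu=m_z^{-1}m_{z'}$ and $\sigma=\sigma_z^{-1}\sigma_{z'}$. Since $k_D(x_z,x_{z'})$ is bounded, \eqref{qh} shows that $\mu$ and $\sigma$ range over compact sets of similarities. The map $F'=\sigma F_{z'}\mu^{-1}$ is a chart for $(D_z,f_z)$, with $f_zF'=\mu\Phi_{z'}\mu^{-1}$.

Along any sequence we may assume that $\mu$, $\sigma$ and the two triples in $\mathcal K$ converge. By \eqref{balls}, the two limit pairs are related by the limit similarities. So $F_z$ and $F'$ converge to charts for the same pair. Now $E_z^{-1}E_{z'}$ equals $(F_z^{-1}F')\mu$ on $\HH$ and $\mu$ on $\{t\le0\}$, and Lemma~\ref{transition} gives (P2).

\medskip
\noindent\textbf{\emph{Part 4 of the proof: A collar at every scale}}

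Let $\chi\ge0$ be continuous on $\R^{n-1}$ and supported in $[-1,1]^{n-1}$, with $\sum_{a\in\Z^{n-1}}\chi(\xi-a)=1$. By (P1), there is $\varepsilon>0$ such that for all $z$
\[
\Phi_z\big([-1,1]^{n-1}\times(-\infty,\varepsilon]\big)\subset\Gamma:=[-\tfrac54,\tfrac54]^{n-1}\times(-\infty,\tfrac14].
\]
Let $\vartheta$ be continuous and nonincreasing, with $\vartheta=1$ on $(-\infty,0]$ and $\vartheta=0$ on $[\varepsilon,\infty)$. Then
\[
\pi(\xi,t)=(\xi,\ t-\chi(\xi)\vartheta(t))
\]
is a homeomorphism of $\R^n$.

For $r>0$ and $a\in\Z^{n-1}$, put $z=(ra,r)$ and $Q_{r,a}=E_z\pi E_z^{-1}$. This homeomorphism of $X$ is the identity outside $f^{-1}(m_z\Gamma)$. On the lower half-space it does not depend on the chart:
\[
Q_{r,a}(\xi,t)=(\xi,\ t-r\chi(\xi/r-a))\qquad\text{for }t\le0 .
\]
As $a$ runs through one residue class modulo $3$, the sets $m_z\Gamma$ are disjoint and locally finite. The corresponding maps $Q_{r,a}$ therefore combine to a homeomorphism of $X$. Let $Q_r$ be the composition of these $3^{n-1}$ homeomorphisms, in a fixed order, and let $P_r=Q_r^{-1}$.

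Write $\hgt(x)$ for the last coordinate of $f(x)$, and call the remaining coordinates its horizontal part. Put $Y=X\setminus\{t<0\}$ and $Y_r=P_r(Y)$. We claim the following.
\begin{enumerate}
\item[(Q1)] $P_r(\xi,t)=(\xi,t+r)$ for $t\le-r$. In particular $Y_r\subset D$.
\item[(Q2)] $P_r$ is the identity on $\{\hgt>r/4\}$, and it changes the horizontal part of $f$ by at most $Cr$.
\item[(Q3)] For each $M$, the maps $E_z^{-1}P_rE_z$ with $z=(\xi,t)$ and $1/M\le r/t\le M$ form a precompact subset of $\Homeo(\R^n)$.
\item[(Q4)] There is $\lambda\in(0,1/2)$ such that $\hgt\ge\lambda r$ on $Y_r$ for all $r$.
\end{enumerate}

Property (Q1) holds because the translates of $\chi$ sum to $1$. Property (Q2) holds because each $Q_{r,a}$ preserves the set $f^{-1}(m_z\Gamma)$ and is the identity outside it.

For (Q3), fix a compact $K\subset\R^n$. By (P1), the horizontal part of $f$ on $E_z(K)$ is within $C_Kr$ of $\xi$. It moves by at most $Cr$ during the whole composition. So only those $Q_{r,a}$ with $|ra-\xi|\le C_K'r$ act on these points. Hence, on $K$, both $E_z^{-1}P_rE_z$ and its inverse agree with products of boundedly many maps
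\[
(E_z^{-1}E_{z'})\,\pi^{\pm1}\,(E_z^{-1}E_{z'})^{-1}
\]
with $h(z,z')$ bounded. By (P2), both families are equicontinuous and bounded on $K$. The Arzel\`a--Ascoli theorem gives (Q3).

For (Q4), let $x\in Y$ and $f(x)=(\xi,t)$ with $t<\lambda r$. Take $z=(\xi,r)$ and $w=E_z^{-1}(x)$. Then $\Phi_z(w)=(0,t/r)$, so by (P1) the point $w$ is as close to $0$ as we wish if $\lambda$ is small. The map $E_z^{-1}Q_rE_z$ sends $0$ to $(0,-1)$, and these maps are equicontinuous by (Q3). Thus $Q_r(x)\in\{t<0\}$ if $\lambda$ is small enough. This means that $x\notin Y_r$.

\medskip
\noindent\textbf{\emph{Part 5 of the proof: Stacking the collars}}

For $k\in\Z$ put $r_k=\lambda^k$ and $s_k=r_k/(1-\lambda)$, so that $s_k-s_{k+1}=r_k$. We abbreviate $P_{r_k}$ and $Y_{r_k}$ to $P_k$ and $Y_k$. By (Q2) and (Q4),
\begin{equation}\label{nested}
\{\hgt>r_k/4\}\subset Y_k\subset\{\hgt\ge r_{k+1}\},\qquad P_i=\id\ \text{ on }Y_k\ \text{ for }i>k .
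\end{equation}
The sets $Y_k$ therefore increase with $k$, their union is $D$, and their intersection is empty. Define
\begin{equation}\label{G}
G(\xi,t)=P_{k+1}P_k\cdots P_j(\xi,\ t-s_j)\qquad\text{for }s_{k+1}\le t\le s_j,\ j\le k .
\end{equation}

\emph{Step 1: $G$ is a well-defined homeomorphism onto $D$.} If $t\le s_{j+1}$, then $P_j(\xi,t-s_j)=(\xi,t-s_{j+1})$ by (Q1). So the value does not depend on $j$. For $s_{k+1}\le t\le s_k$ it equals $P_{k+1}P_k(\xi,t-s_k)$. This point lies in $Y_{k+1}$ and is fixed by all later maps $P_i$. So the value does not depend on $k$ either, and $G$ is continuous.

By (Q1), $P_k$ maps $\{-r_k\le t<0\}$ bijectively onto $Y\setminus Y_k$. By \eqref{nested}, $P_{k+1}$ maps this set onto $Y_{k+1}\setminus Y_k$. Thus $G$ takes the slab $\{s_{k+1}\le t<s_k\}$ bijectively onto $Y_{k+1}\setminus Y_k$. Hence $G:\HH\to D$ is a continuous bijection, and it is a homeomorphism by invariance of domain.

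\emph{Step 2: The distance bound in \eqref{goal}.} On the slab above, \eqref{nested} gives $r_{k+2}\le\hgt(G)\le r_k/4$. By (Q2), the horizontal part of $fG(\xi,t)$ is within $Cr_k$ of $\xi$. So $h(fG(z),z)\le C$.

\emph{Step 3: Uniform continuity.} Fix a closed hyperbolic ball $K$ centred at $o$, and let $z\in\HH$. On $m_z(K)$, formula \eqref{G} involves boundedly many maps $P_i$, and their scales $r_i$ are comparable to the height of $z$. Therefore
\[
\sigma_z^{-1}Gm_z=F_z\circ p_z\qquad\text{on }K,
\]
where $p_z$ is a bounded translation followed by boundedly many maps $E_z^{-1}P_iE_z$. By (Q3), the maps $p_z$ form a precompact subset of $\Homeo(\R^n)$. By Step 2 and (P1), the sets $p_z(K)$ lie in a fixed compact subset of $\HH$.

Since $\mathcal K$ is compact, every sequence of the maps $\sigma_z^{-1}Gm_z$ has a subsequence that converges uniformly on $K$. The limit is a continuous \emph{injective} map of $K$ into the limit of the domains $D_z$.

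Now consider sequences $z_j,z_j'\in\HH$, with the pair $(D,f)$ allowed to vary. If $h(z_j,z_j')\to0$, this compactness gives $k_D(Gz_j,Gz_j')\to0$. Conversely, suppose that $k_D(Gz_j,Gz_j')\to0$. By Step 2, the points $m_{z_j}^{-1}(z_j')$ lie in a fixed ball $K$. Injectivity of the limit maps forces them to tend to $o$, that is, $h(z_j,z_j')\to0$.

Both metrics are geodesic, so $G$ and $G^{-1}$ have a modulus of continuity depending only on $n,A,\Lambda$. This proves \eqref{goal}, and Theorem~\ref{TV} completes the proof of Theorem~\ref{glue}. \qed

\end{document}
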